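\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\makeatletter
\let\c@theorem\c@equation
\makeatother

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
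\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.}}

\begin{document}
\title{Signalizer functors and covers of the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let an elementary abelian $p$-group $A$ act on a finite group $G$. A signalizer
functor assigns to each nonidentity $a\in A$ a $p'$-subgroup of $C_G(a)$, in a
compatible way. When $A$ has rank at least $3$, such a functor is known to be
complete if its values are solvable, or if their simple sections are known
groups. We prove completeness with no hypothesis on the values, using neither
the classification of finite simple groups nor the Odd Order Theorem. We also
prove that the poset of nonidentity $p$-subgroups of $G\rtimes A$ is
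Cohen--Macaulay over $\ZZ$ for every $p'$-group $G$. This answers the
homological form of a question asked by Quillen in 1978. Both proofs reduce
Galois covers of the projective line modulo $p$. An application is given to
automorphisms of linking systems.
\end{abstract}

\maketitle

\section{Introduction}

The centric linking system $\cL_S^c(G)$ of a finite group $G$ with Sylow
$p$-subgroup $S$ is obtained from the transporter category on the $p$-centric
subgroups $P\leq S$ by factoring out the cores $O_{p'}(C_G(P))$. These cores are
therefore invisible to fusion systems and linking systems, and they stand in the
way when one tries to return from a linking system to the group. An example is
the comparison map $\kappa_G\colon\Out(G)\to\Out(\cL_S^c(G))$.Glauberman and Lynd \cite{GL21} showed that its kernel is a $p'$-group when
$O_{p'}(G)=1$, by an argument which for odd $p$ rests on the Classification of
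Finite Simple Groups (CFSG). The basic problem about cores is to decide when
they fit together into a single $p'$-subgroup of $G$. The theorem which solves
it is one of the main tools in the classification, and in its full generality
it has itself depended on the classification. In this paper we remove that
dependence, and we prove a higher-dimensional counterpart.

Let $A$ be an elementary abelian $p$-group acting on a finite group $G$. An
\emph{$A$-signalizer functor} $\theta$ on $G$ assigns to each
$a\in A^\#=A-\{1\}$ an $A$-invariant $p'$-subgroup $\theta(a)$ of $C_G(a)$ such
that
\[
\theta(a)\cap C_G(b)\leq\theta(b)\qquad\text{for all }a,b\in A^\#.
\]
It is \emph{complete} if $W=\gen{\theta(a)\mid a\in A^\#}$ is a $p'$-group and
$C_W(a)=\theta(a)$ for all $a\in A^\#$. We prove the following without the CFSG.

\begin{theorem}\label{T:sft}
Let $p$ be a prime, and let $A$ be an elementary abelian $p$-group of rank at
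least $3$ acting on a finite group $G$. Then every $A$-signalizer functor on $G$
is complete.
\end{theorem}

Signalizer functors were introduced by Gorenstein \cite{Gor69}. When all the
groups $\theta(a)$ are solvable, completeness was proved by Goldschmidt
\cite{Gol72} for rank at least $4$ or $p=2$, and by Glauberman \cite{Gla76} in
general. With the Odd Order Theorem, this settles the case $p=2$. The
nonsolvable case is due to McBride \cite{McB82}, with a second proof by Flavell
\cite{Fla}. Both assume that the simple sections of the $\theta(a)$ are known
simple groups, or share certain properties with them. Thus the conclusion of
Theorem~\ref{T:sft} was available as a consequence of the CFSG, and what is new
is that no information about simple groups is needed. The only group theory in
our proof is Sylow's theorem and the elementary fact \eqref{E:gen} below. There
is no minimal counterexample, and all primes are treated alike.

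Theorem~\ref{T:sft} says that a $p'$-group can be assembled from the fixed points
of $A$ once the rank is $3$. Our second theorem describes what is gained from
larger rank. For a finite group $\Gamma$, let $\cA_p(\Gamma)$ be the poset of
nonidentity elementary abelian $p$-subgroups of $\Gamma$.

\begin{theorem}\label{T:cm}
Let $A$ be an elementary abelian $p$-group of rank $r\geq1$ acting on a finite
$p'$-group $G$. Then
\[
\tilde H_i(\cA_p(G\rtimes A);\ZZ)=0\qquad\text{for all }i\neq r-1.
\]
Moreover, $\cA_p(G\rtimes A)$ is Cohen--Macaulay over $\ZZ$.
\end{theorem}

Quillen proved that this poset is Cohen--Macaulay when $G$ is solvable, and asked
whether solvability can be dropped \cite[Theorem~11.2, Problem~12.3]{Qui78}.
As far as we know, Theorem~\ref{T:cm} is new even if the CFSG is granted.
Quillen's question is phrased in terms of homotopy rather than homology. By the
Hurewicz theorem, Theorem~\ref{T:cm} reduces it to simple connectivity for
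$r\geq3$, a problem studied by Aschbacher \cite{Asc93}. We do not prove simple
connectivity here.

Combined with a standard argument of Gorenstein and Walter,
Theorem~\ref{T:sft} gives the following statement about $\kappa_G$, again without
the CFSG. Let $\mathfrak{G}$ be the graph whose vertices are the elementary
abelian $p$-subgroups of $G$ of rank at least $3$, two being joined when their
intersection is noncyclic.

\begin{theorem}\label{T:kappa}
Let $G$ be a finite group with Sylow $p$-subgroup $S$ and with $O_{p'}(G)=1$.
Assume that every $p$-local subgroup of $G$ is $p$-constrained, and that
$\mathfrak G$ is nonempty and connected. Then $\cL_S^c(G)$ is the transporter
category of $G$ on the $p$-centric subgroups of $S$, and $\kappa_G$ is injective.
\end{theorem}

The proofs of Theorems~\ref{T:sft} and \ref{T:cm} are geometric. A list of
elements of $G\rtimes A$ with product $1$ determines a branched cover of the
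projective line. If their images in $A$ satisfy no further relation, then the
quotient of this cover by $G$ is a generalized Fermat curve, and every component
of its stable reduction modulo $p$ is fixed pointwise by a nonidentity element of
$A$. This allows a cover, which is a global object, to be described by $p$-local
data. For Theorem~\ref{T:sft}, covers with three branch points provide a
partially defined multiplication, and covers with four branch points provide an
associative law. The latter require rank $3$. For Theorem~\ref{T:cm} we allow up
to $r+1$ branch points.

The idea that reduction of covers detects $p$-local subgroups goes back to
Raynaud's proof of Abhyankar's conjecture for the affine line \cite{Ray94}. It
was recently used in a classification-free argument for the blockwise Alperin
weight conjecture \cite{OAI26}. That work encouraged the present approach,
although it proceeds quite differently, by counting covers of curves of genus
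one, and we use none of its results. The passage from Kummer to Artin--Schreier
equations in Lemma~\ref{L:as} is that of Sekiguchi, Oort, and Suwa \cite{SOS89}.

Section~\ref{S:covers} contains what we need about covers.
Theorems~\ref{T:sft}, \ref{T:cm}, and \ref{T:kappa} are proved in
Sections~\ref{S:sft}, \ref{S:cm}, and \ref{S:kappa}, respectively.

\subsection*{Terminology and notation}
Groups act on the left, and ${}^gx=gxg^{-1}$. If a noncyclic abelian $p$-group
$D$ acts on a finite $p'$-group $W$, then
\begin{equation}\label{E:gen}
W=\gen{C_W(d)\mid d\in D^\#}
\end{equation}
by \cite[Theorem~6.2.4]{Gor80}. The realization of a finite poset $\cP$ is
written $|\cP|$. The poset is \emph{Cohen--Macaulay over $\ZZ$} if its maximal
chains have equal length and each open interval of $\cP\cup\{\pm\infty\}$ has
reduced integral homology only in its top dimension.

We fix an isomorphism of fields $\CC\cong\bar\QQ_p$. In this way any finite
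diagram of complex varieties is defined over a finite extension of $\QQ_p$. We
set $\zeta=e^{2\pi i/p}$ and $\varpi=\zeta-1$.

\section{Covers of the projective line}\label{S:covers}

In Sections~\ref{S:covers}--\ref{S:cm}, $A$ is an elementary abelian $p$-group
acting on a finite group $G$, and $\Gamma=G\rtimes A$. Bars denote images under
the projection $\Gamma\to A$. Elements of $\Gamma$ are \emph{independent} if
their images in $A$ are linearly independent over $\FF_p$.

\subsection{Covers}
A \emph{$\Gamma$-cover} over a field of characteristic $0$ is a smooth projective
curve $Y$, possibly disconnected, with an action of $\Gamma$ and a finite
invariant map $Y\to\PP^1$ which is a $\Gamma$-torsor away from $n\geq3$ given
points $t_1,\dots,t_n$. All the points of $Y$ above the $t_i$ are regarded as
\emph{marked}.

Suppose that $t_1,\dots,t_n$ lie in this cyclic order on the circle
$\PP^1(\mathbb R)$, and let $g_1,\dots,g_n\in\Gamma$. Take copies of the upper and
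lower half planes indexed by $\Gamma$. Along the arc from $t_{i-1}$ to $t_i$,
glue the upper sheet $\gamma$ to the lower sheet $\gamma g_i$, with indices read
modulo $n$. By the Riemann existence theorem, the result compactifies to a
$\Gamma$-cover over $\CC$. The upper sheet $1$ is called \emph{distinguished},
and its limit point above $t_i$ is denoted $y_i$. The monodromy around $t_i$ is
$\gamma_i=g_ig_{i+1}^{-1}$, and the stabilizer of $y_i$ is $\gen{\gamma_i}$. The
cover with its distinguished sheet depends only on the $t_i$ and the $\gamma_i$,
and we denote it by $Y(\gamma_1,\dots,\gamma_n)$. Every list with
$\gamma_1\cdots\gamma_n=1$ occurs.

Taking the upper sheet $g$ as the distinguished one replaces $\gamma_i$ by
${}^g\gamma_i$ and $y_i$ by $gy_i$. When $n=3$, the action of
$\mathrm{PSL}_2(\mathbb R)$ shows that the position of the $t_i$ is immaterial, and
that permuting the $\gamma_i$ cyclically merely renumbers the $y_i$.

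A $\Gamma$-cover $Y$ is \emph{of Fermat type} if the inertia groups of
$Y/G\to\PP^1$ generate a subgroup of $A$ of rank $n-1$. For
$Y(\gamma_1,\dots,\gamma_n)$ this means that $\gamma_1,\dots,\gamma_{n-1}$ are
independent. If the ground field is algebraically closed and $t_n=\infty$, then
by Kummer theory the function field of each component of $Y/G$ is generated by
$p$-th roots of $t-t_1,\dots,t-t_{n-1}$.

\subsection{Reduction modulo $p$}
Set $\wp(w)=((1+\varpi w)^p-1)/\varpi^p$.

\begin{lemma}\label{L:as}
\textup{(a)} Let $R$ be a $\ZZ_p[\zeta]$-algebra, and let $u\in R$ be such that
$1+\varpi^pu$ is invertible. The equation $\wp(w)=u$ defines a finite \'etale
$\ZZ/p$-torsor over $R$. Over $R[1/p]$ it is the torsor of $p$-th roots of
$1+\varpi^pu$, and modulo $\varpi$ it is given by $w^p-w=u$.

\textup{(b)} Over an algebraically closed field of characteristic $p$, each
component of a curve defined by equations $w_i^p-w_i=c_iz$, $1\leq i\leq m$, with
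constants $c_i$, is an affine line.
\end{lemma}
\begin{proof}
Since $p/\varpi^{p-1}\equiv-1\pmod\varpi$, the polynomial $\wp$ is monic,
integral, and congruent to $w^p-w$. Its derivative is a unit multiple of
$(1+\varpi w)^{p-1}$, and $\ZZ/p$ acts by $w\mapsto\zeta w+1$. This gives (a).
The curve in (b) is a smooth one-dimensional closed subgroup of
$\mathbb G_a^{m+1}$, so its identity component is isomorphic to $\mathbb G_a$.
\end{proof}

Let $Y$ be a $\Gamma$-cover over the fraction field of a discrete valuation ring
of mixed characteristic $(0,p)$. After a finite extension, the marked curve $Y$
has a unique stable model \cite{DM69,Knu83}, to which the action of $\Gamma$
extends. Stable curves are allowed here to be disconnected. The geometric special
fibre $C$ is the \emph{stable reduction} of $Y$. If $Y$ is of Fermat type, we call
$C$ a \emph{reduction of Fermat type}. Extension of the algebraically closed
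ground field of $C$ affects nothing below and will be ignored. The stable
reduction of $Y(\gamma_1,\gamma_2,\gamma_3)$ is written
$C(\gamma_1,\gamma_2,\gamma_3)$.

The marked points of $Y$ specialize to distinct smooth points of $C$, so their
stabilizers do not change. For an irreducible component $v$ of $C$, let $I_v$ be
the subgroup of $\Gamma$ which fixes $v$ pointwise. We call $C$ \emph{tame} if
the stabilizer in $G$ of each closed point of $C$ is a $p'$-group.

\begin{lemma}\label{L:inertia}
If $C$ is a tame reduction of Fermat type, then $I_v$ is a nonidentity $p$-group
for every irreducible component $v$ of $C$.
\end{lemma}
\begin{proof}
Let $\cY$ be a stable model with generic fibre $Y$ and special fibre $C$, and set
$X=Y/G$. We first recall why $\cY/G$ is the stable model of the marked curve
$X$. The action of a point stabilizer in $G$ on the completed local ring of $\cY$
can be linearized, since the stabilizer is a $p'$-group. Hence an element
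$g\in G^\#$ which fixes a smooth point of $C$, or interchanges the branches at a
node, fixes a point of $Y$ specializing to the point in question. But fixed
points on $Y$ are marked. So $G$ acts freely on the unmarked smooth points of
$C$ and interchanges no branches. It follows that $C\to C/G$ is a tame admissible
cover. By the Riemann--Hurwitz formula, the quantity
$2\cdot\text{genus}-2+\#\{\text{special points}\}$ has the same sign for a
normalized component of $C$ as for its image. Thus $\cY/G$ is stable. We also
see that $I_v\cap G=1$, so $I_v$ is a $p$-group.

Assume that $I_v=1$. Work over a complete algebraically closed extension of the
ground field, with residue field $k$, and take $t_n=\infty$. The component $v$
determines a point $\eta$ of the Berkovich curve $Y^{\mathrm{an}}$. Its image
$\xi$ in the line is the Gauss point of a disc $|t-b|\leq\rho$. Choose $c$ with
$|c|=\rho$, and put $z=(t-b)/c$, so that the residue field at $\xi$ is
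$k(\tilde z)$. The stabilizer $\Gamma_v$ is the decomposition group at $\eta$, so
$[k(v):k(\tilde z)]\leq|\Gamma_v|$. As $\Gamma_v$ is faithful on $k(v)$, this
extension is Galois. In particular,
\begin{equation}\label{E:sep}
\text{$\tilde z$ is not a $p$-th power in $k(v)$.}
\end{equation}

Let $\delta=\min_{i<n}|b-t_i|$, attained at $i=1$ say. Recall that $t-t_1$ is a
$p$-th power on each component of $Y$. If $\delta\leq\rho$, then $(t-t_1)/c$
reduces to $\tilde z$ plus a constant, contrary to \eqref{E:sep}. If
$|\varpi|^p\delta<\rho<\delta$, write
\[
(t-t_1)/(b-t_1)=1+d^pz=(1+dw)^p,
\]
where $d$ is a constant with $|\varpi|<|d|<1$. Then
$w^p+\sum_{0<j<p}\binom pj d^{j-p}w^j=z$, and the coefficients in the sum have
absolute value less than $1$. So $\tilde w^p=\tilde z$, again contrary to
\eqref{E:sep}.

Therefore $\xi$ lies in the closed disc $\Delta$ given by
$|t-b|\leq|\varpi|^p\delta$, which contains no $t_i$. In a coordinate $z'$ which
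is centered at $b$ and identifies $\Delta$ with the unit disc, we have
$(t-t_i)/(b-t_i)=1+\varpi^pc_iz'$ with $|c_i|\leq1$. By Lemma~\ref{L:as}, the
preimage of $\Delta$ in $X^{\mathrm{an}}$ has a smooth formal model whose special
fibre is a disjoint union of affine lines. So it is a disjoint union of closed
discs without marked points. The image of $\eta$ lies in one of them, and it is a
vertex of the stable model $\cY/G$. This is impossible, since a vertex of the
stable model has positive genus or has valence at least $3$ in the minimal
skeleton \cite[Section~4]{BPR13}, and an unmarked closed disc contains no such
point.
\end{proof}

\subsection{Four branch points}

\begin{proposition}\label{P:family}
Let $\gamma_1\gamma_2\gamma_3\gamma_4=1$ in $\Gamma$, with
$\gamma_1,\gamma_2,\gamma_3$ independent. There is a family of stable marked
curves with $\Gamma$-action over a connected noetherian scheme $Z$ of
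characteristic $p$, with marked sections $y_1,\dots,y_4$, such that the following
hold.
\begin{enumerate}
\item[(a)] Every geometric fibre is a reduction of Fermat type.
\item[(b)] One geometric fibre is the union of
$C(\gamma_1,\gamma_2,(\gamma_1\gamma_2)^{-1})$ and
$C(\gamma_1\gamma_2,\gamma_3,\gamma_4)$, where the third distinguished point of
the former is glued equivariantly to the first of the latter. The remaining
distinguished points are $y_1,\dots,y_4$.
\item[(c)] Another geometric fibre contains
$C(\gamma_2,\gamma_3,(\gamma_2\gamma_3)^{-1})$ as a union of components, its first
two distinguished points being $y_2$ and $y_3$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $(t_1,t_2,t_3,t_4)=(0,\tau,1,\infty)$. The punctured lines form a topological
fibre bundle over $M=\PP^1-\{0,1,\infty\}$. The fundamental group of the total
space is the semidirect product of that of a fibre by the free group
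$\pi_1(M)$. Since $\Gamma$ is finite, a subgroup of finite index in $\pi_1(M)$
fixes the monodromy homomorphism of $Y(\gamma_1,\dots,\gamma_4)$. By the Riemann
existence theorem \cite[XII.5.1]{SGA1} and Abhyankar's lemma, we obtain a family
of $\Gamma$-covers over a connected finite \'etale cover $T^\circ$ of $M$, equal
to $Y(\gamma_1,\dots,\gamma_4)$ along a lift of the interval $0<\tau<1$. All its
fibres are of Fermat type. After enlarging $T^\circ$, all marked points are
sections.

The family is defined over a finite extension of $\QQ_p$, with ring of integers
$\cO$ say. Choose an integral proper flat $\cO$-scheme $\cT$ containing
$T^\circ$ as a dense open subset. After replacing $\cT$ by a normal alteration,
the family extends to a family of stable marked curves over $\cT$
\cite[2.24, 4.17]{dJ96}. The action of $\Gamma$ extends too, since $\cT$ is normal
and automorphism schemes of stable curves are finite. Let $Z$ be the special
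fibre of $\cT$. It is connected, because $\cT$ is connected and proper over the
henselian ring $\cO$. The local ring of $\cT$ at any point of $Z$ is dominated by
a discrete valuation ring of the function field of $\cT$, and this proves (a).

The generic fibre of $\cT$ is a curve finite over the $\tau$-line, so our lifted
interval lifts further to a path $[0,1]\to\cT(\CC)$. The stable curve at
$\tau=0$ is the admissible cover obtained by pinching the preimage of a circle
around $t_1$ and $t_2$ \cite[Section~4]{HM82}. Each sheet is pinched into two, and
the limit is the union of $Y(\gamma_1,\gamma_2,(\gamma_1\gamma_2)^{-1})$ and
$Y(\gamma_1\gamma_2,\gamma_3,\gamma_4)$, glued as in (b). This
$\bar\QQ_p$-point of $\cT$ specializes to a point of $Z$. Gluing the two stable
models gives a stable model of the union, so uniqueness of stable models gives
(b). The same argument at $\tau=1$ gives (c).
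\end{proof}

\section{Completeness of signalizer functors}\label{S:sft}

In this section we fix an $A$-signalizer functor $\theta$ on $G$ and prove
Theorem~\ref{T:sft}. For $1\neq B\leq A$, set
\[
\theta(B)=\bigcap_{b\in B^\#}\theta(b)\qquad\text{and}\qquad
M_B=\theta(B)A\leq\Gamma.
\]
By the defining condition on $\theta$, we have $\theta(\gen a)=\theta(a)$ for
$a\in A^\#$, and we write $M_a$ for $M_{\gen a}$. The same condition gives
\begin{equation}\label{E:balance}
N_{M_B}(B')=C_{\theta(B)}(B')A\leq M_{B'}\qquad\text{for }1\neq B'\leq A.
\end{equation}

A \emph{label of type $B$} is a left coset of $M_B$ in $\Gamma$. The type is part
of the data, and $\Gamma$ acts on labels by left multiplication. Two labels
\emph{meet} if they have an element in common. Labels of the same type which meet
are equal.

Let $\lambda$ be a label of type $B$, and let $E\neq1$ be a $p$-subgroup of
$\Gamma$ which fixes $\lambda$. As $A$ is a Sylow $p$-subgroup of $M_B$, there is
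$\gamma\in\lambda$ with $E\leq{}^\gamma A$, and then $E={}^\gamma\bar E$. Define
\[
\lambda|E=\gamma M_{\bar E},
\]
a label of type $\bar E$. Two choices of $\gamma$ differ by an element of
$N_{M_B}(\bar E)$, so this is well defined by \eqref{E:balance}. Clearly
$g(\lambda|E)=(g\lambda)|{}^gE$ for $g\in\Gamma$, and $\lambda|E=\lambda$ if
$B=\bar E$.

\begin{lemma}\label{L:meet}
Let $\lambda$ and $\mu$ be labels which meet, and let $E$ and $E'$ be nonidentity
subgroups of a $p$-subgroup $Q$ fixing both. Then $\lambda|E$ meets $\mu|E'$. In
particular, $\lambda|E=\mu|E$.
\end{lemma}
\begin{proof}
The set $\lambda\cap\mu$ is fixed by $Q$, and it is a left coset of a subgroup
with Sylow $p$-subgroup $A$. So $Q\leq{}^\gamma A$ for some
$\gamma\in\lambda\cap\mu$, and $\gamma$ lies in both $\lambda|E$ and $\mu|E'$.
\end{proof}

\begin{definition}
Let $C$ be a stable marked curve with $\Gamma$-action. A \emph{labelling} of $C$
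is a $\Gamma$-equivariant map $v\mapsto\lambda_v$ from irreducible components to
labels, such that $\lambda_v$ meets $\lambda_{v'}$ whenever $v$ meets $v'$.
Suppose $y$ is a marked point on $v$ with stabilizer $\gen\gamma$, where
$\bar\gamma\neq1$. The \emph{value} of the labelling at $y$ is
$\lambda_v|O_p(\gen\gamma)$. It is a label of type $\gen{\bar\gamma}$ which is
fixed by $\gamma$.
\end{definition}

The next lemma is the heart of the proof.

\begin{lemma}\label{L:transport}
Let $C$ be a reduction of Fermat type, and let $C'$ be a specialization of $C$ in
a family of stable marked curves with $\Gamma$-action.
\begin{enumerate}
\item[(a)] $C$ has a labelling with prescribed values at the marked points if and
only if $C'$ does.
\item[(b)] If $C$ has a labelling, then it has one with the same values in which
the component through each marked point is labelled by the value at that point.
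\end{enumerate}
\end{lemma}
\begin{proof}
Each component $w$ of $C'$ lies in the closure of a unique component $c(w)$ of
$C$. The map $c$ is equivariant, and it is a contraction of dual graphs. That is,
the components in $c^{-1}(v)$ have nonempty connected union, and distinct
components $v$ and $v'$ meet if and only if some $w\in c^{-1}(v)$ meets some
$w'\in c^{-1}(v')$. Also, $I_v$ fixes each $w\in c^{-1}(v)$ pointwise. If
$\lambda$ is a labelling of $C$, then $w\mapsto\lambda_{c(w)}$ is a labelling of
$C'$ with the same values.

Conversely, let $\mu$ be a labelling of $C'$. Suppose $g\in G$ fixes a point on a
component $w$ of $C'$. Then $\mu_w$ and $g\mu_w$ meet and have the same type, so
they are equal. Hence the stabilizer in $G$ of that point lies in a conjugate of
some $\theta(B)$, and $C'$ is tame. The fixed locus of an element of order $p$ in
$G$ is closed in the total space of the family, so it has closed image in the
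base. Thus $C$ is tame as well. By Lemma~\ref{L:inertia}, every $I_v$ is a
nonidentity $p$-group, and we may define
\[
\lambda_v=\mu_w|I_v\qquad\text{for }w\in c^{-1}(v).
\]
This is independent of $w$, by Lemma~\ref{L:meet} and the connectedness of
$c^{-1}(v)$. It is therefore equivariant.

Let $v$ and $v'$ be distinct components which meet, and choose $w\in c^{-1}(v)$
and $w'\in c^{-1}(v')$ meeting at a node. The group $I_v$ fixes $w$ and this node,
so it stabilizes $w'$. Hence it stabilizes $v'$ and normalizes $I_{v'}$. Likewise
$I_{v'}$ stabilizes $w$. So $I_vI_{v'}$ is a $p$-group fixing $\mu_w$ and
$\mu_{w'}$, and $\lambda_v$ meets $\lambda_{v'}$ by Lemma~\ref{L:meet}. Thus
$\lambda$ is a labelling of $C$.

Finally, let $y$ be a marked point with stabilizer $\gen\gamma$, lying on $v$ in
$C$ and on $w$ in $C'$. Since $\gamma$ fixes $\mu_w$ and $A$ has exponent $p$, the
group $O_p(\gen\gamma)$ has order $p$. It contains $I_v$, so it equals $I_v$.
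Hence $\lambda_v$ is the value of $\mu$ at $y$, and also the value of $\lambda$ at
$y$. This proves (a), and the case $C'=C$ proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sft}]
We may assume that $G=\gen{\theta(a)\mid a\in A^\#}$. Fix $a\in A^\#$. Applying
\eqref{E:gen} to the action on $\theta(a)$ of a complement to $\gen a$ in $A$, we
see that
\begin{equation}\label{E:genb}
G=\gen{\theta(b)\mid b\in A-\gen a}.
\end{equation}

\step1 We define a relation. For $b\in A^\#$, let $\Omega_b$ be the set of pairs
$(\gamma,\lambda)$, where $\gamma\in Gb$ and $\lambda$ is a label of type $\gen b$
fixed by $\gamma$. The group $G$ acts on $\Omega_b$ by
$g(\gamma,\lambda)=({}^g\gamma,g\lambda)$. Call the pairs $(\gamma,M_b)$ with
$\gamma\in\theta(b)b$ \emph{standard}, and set $e_b=(b,M_b)$. Since
$\Gamma=GM_b$, every member of $\Omega_b$ is $G$-conjugate to a standard pair, and
\begin{equation}\label{E:count}
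|\Omega_b|=|G:\theta(b)|\,|\theta(b)|=|G|.
\end{equation}

Let $x=(\gamma,\lambda)$ and $x'=(\gamma',\lambda')$ be two pairs with $\gamma$
and $\gamma'$ independent. Write $x\to x'$ if
$C(\gamma,\gamma',(\gamma\gamma')^{-1})$ has a labelling with values $\lambda$ at
$y_1$ and $\lambda'$ at $y_2$. Changing the distinguished sheet shows that this
relation is $G$-invariant.

\step2 We show that $x\to e_c$ and $e_c\to x$ whenever $x\in\Omega_b$ is standard
and $b,c$ are independent. In both cases the monodromy elements lie in $M_b$. The
curve is therefore a disjoint union of translates $gC_0$, indexed by the cosets
$gM_b$, where $C_0$ is $M_b$-invariant and contains the distinguished points.
Give every component of $gC_0$ the label $gM_b$. This is a labelling, and its
values at the two points concerned are $M_b|\gen b=M_b$ and $M_b|\gen c=M_c$.

\step3 Let $a,b,c$ be independent, let $x=(\gamma,\lambda)\in\Omega_a$, and let
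$x'=(\gamma',M_b)\in\Omega_b$ be standard. We show that
\[
x\to e_c\quad\Longrightarrow\quad x\to x'.
\]
Apply Proposition~\ref{P:family} to
\[
(\gamma_1,\gamma_2,\gamma_3,\gamma_4)
=((\gamma c)^{-1},\ \gamma,\ \gamma',\ \gamma'^{-1}c).
\]
The first three of these elements are independent. The fibre in part (b) is glued
from $C((\gamma c)^{-1},\gamma,c)$ and $C(c^{-1},\gamma',\gamma'^{-1}c)$. Since
$x\to e_c$, the first curve has a labelling with values $\lambda$ and $M_c$ at its
second and third distinguished points. Since $e_{c^{-1}}\to x'$ by Step 2, the
second has a labelling with values $M_c$ and $M_b$ at its first and second
distinguished points. By Lemma~\ref{L:transport}(b), we may assume that the two
components through each glued point have the same label. So the glued curve has a
labelling with values $\lambda$ at $y_2$ and $M_b$ at $y_3$.

Any two points of the connected noetherian scheme $Z$ are joined by a chain of
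specializations and generizations. By Proposition~\ref{P:family}(a) and
Lemma~\ref{L:transport}(a), every geometric fibre has a labelling with these
values. Restricting to the subcurve $C(\gamma,\gamma',(\gamma\gamma')^{-1})$ in
Proposition~\ref{P:family}(c), we conclude that $x\to x'$.

\step4 We show that $x\to x'$ for all $x\in\Omega_a$, all $b\in A-\gen a$, and all
standard $x'\in\Omega_b$. Set $N_b=\{x\in\Omega_a\mid x\to e_b\}$. By Step 3,
$N_b=N_c$ if $a,b,c$ are independent. Given $b,b'\in A-\gen a$, there is an
element $c$ outside $\gen{a,b}\cup\gen{a,b'}$, because $A$ has rank at least $3$.
So $N=N_b$ does not depend on $b$. As $\theta(b)$ fixes $e_b$, it leaves $N$
invariant, and then so does $G$ by \eqref{E:genb}. By Step 2, $N$ contains the
standard pairs. Hence $N=\Omega_a$, and the assertion follows from Step 3.

\step5 We complete the proof. For $b\in A^\#$, let $X_b\subseteq Gb$ be the set of
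first coordinates of members of $\Omega_b$. Let $b\notin\gen a$, let
$\gamma\in X_a$, and let $\gamma'\in\theta(b)b$. By Step 4, the curve
$C(\gamma,\gamma',(\gamma\gamma')^{-1})$ has a labelling. Its value at $y_3$ is a
label of type $\gen{ab}$ fixed by $\gamma\gamma'$. Thus
\[
X_a\,\theta(b)\,b\subseteq X_{ab}.
\]
The same conclusion for the pair $(ab,b^{-1})$ in place of $(a,b)$ gives
$X_{ab}b^{-1}\subseteq X_a$. So $X_a\theta(b)\subseteq X_a$ for all
$b\notin\gen a$, and $X_a=Ga$ by \eqref{E:genb}.

The first projection $\Omega_a\to Ga$ is therefore surjective, and so it is
bijective by \eqref{E:count}. If $g\in C_G(a)$, then $(a,gM_a)$ and $(a,M_a)$ both
belong to $\Omega_a$, whence $g\in G\cap M_a=\theta(a)$. Thus $C_G(a)=\theta(a)$.
Finally, $a$ normalizes a Sylow $p$-subgroup of $G$ and centralizes no nonidentity
element of it. That subgroup is then trivial, so $G$ is a $p'$-group.
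\end{proof}

\begin{remark}
The finiteness of $G$ is needed to make the covers algebraic. The argument does
not treat signalizer functors with finite values on infinite groups.
\end{remark}

\section{The homology of the Quillen complex}\label{S:cm}

In this section we prove Theorem~\ref{T:cm}. We first isolate two consequences of
the base change theorems in \'etale cohomology.

\begin{lemma}\label{L:extend}
Let $S$ be a normal noetherian scheme with dense open subset $S^\circ$, let
$f\colon U\to S$ be smooth, and let $F$ be a finite group whose order is invertible
on $S$. Let $Y$ be an $F$-torsor over $U^\circ=f^{-1}(S^\circ)$. Assume that there
are sections $e_i$ of $f$ which together meet every component of every geometric
fibre, and that each $e_i^*Y$ is trivial over $S^\circ$. Then $Y$ extends to an
$F$-torsor over $U$.
\end{lemma}
\begin{proof}
Let $j\colon S^\circ\to S$ and $j'\colon U^\circ\to U$ be the inclusions. The
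smooth base change theorem for sheaves of groups \cite[XVI.1.2]{SGA4} gives
$R^1j'_*F=f^*R^1j_*F$. The class of $Y$ is a section of this sheaf, so it is
locally constant on each geometric fibre of $f$. Its pullback along $e_i$ is the
class of $e_i^*Y$. Hence the class is trivial, which means that $Y$ is trivial
over $V\times_UU^\circ$ for some \'etale covering $V\to U$. Since $V$ is normal,
the normalization of $U$ in $Y$ becomes a trivial $F$-torsor over $V$, and so it
is the required extension.
\end{proof}

\begin{lemma}\label{L:nerve}
Let $\cO$ be the ring of integers in a finite extension of $\QQ_p$ inside $\CC$,
let $\cV$ be a proper $\cO$-scheme, and let $\cP$ be a finite poset. Let $\cV_E$,
for $E\in\cP$, be closed subsets of $\cV$ with $\cV_E\subseteq\cV_{E'}$ when
$E\leq E'$. Assume that $\{E\mid m\in\cV_E\}$ has a least element for each point
$m$ of the special fibre. Let $f\colon|\cP|\to\cV(\CC)$ be continuous in the
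complex topology, with $f(|\cP_{\leq E}|)\subseteq\cV_E(\CC)$ for all $E$. Then
\[
f^*\colon H^*(\cV(\CC);\FF_\ell)\longrightarrow H^*(|\cP|;\FF_\ell)
\]
is surjective for every prime $\ell$, including $\ell=p$.
\end{lemma}
\begin{proof}
Write $\Lambda=\FF_\ell$, and write $\Lambda_W$ for the direct image of the
constant sheaf on a closed subset $W$. Form the complex of \'etale sheaves on
$\cV$ with terms
\[
\cD^n=\bigoplus_{E_0<\dots<E_n}\Lambda_{\cV_{E_0}}
\]
and with the simplicial coboundary. There is an augmentation
$\epsilon\colon\Lambda\to\cD^\bullet$. Each simplicial cochain on $\cP$ defines a
global section of $\cD^\bullet$, so there is also a map
$\alpha\colon H^*(|\cP|;\Lambda)\to\mathbb H^*(\cV,\cD^\bullet)$.

The stalk of $\cD^\bullet$ at $m$ is the cochain complex of the poset
$\{E\mid m\in\cV_E\}$. Thus $\epsilon$ is a quasi-isomorphism on the special
fibre. By proper base change \cite[XII.5.5]{SGA4}, restriction to the special
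fibre is an isomorphism on the cohomology of any torsion sheaf. So $\epsilon$
induces an isomorphism
$H^*_{\text{\'et}}(\cV,\Lambda)\to\mathbb H^*(\cV,\cD^\bullet)$. Let
$\beta\colon H^*(|\cP|;\Lambda)\to H^*(\cV(\CC);\Lambda)$ be
$\epsilon^{-1}\alpha$ followed by pullback to $\cV(\CC)$.

Define $\cD'^\bullet$, $\epsilon'$, and $\alpha'$ in the same way on the space
$|\cP|$, using the closed subsets $|\cP_{\leq E}|$. Here $\epsilon'$ is a
quasi-isomorphism, since each stalk of $\cD'^\bullet$ is the cochain complex of
some $\cP_{\geq E}$. Also $\alpha'$ is an isomorphism, since each
$|\cP_{\leq E}|$ is contractible. By the assumption on $f$, restriction gives a
map from the pullback of $\cD^\bullet$ to $\cD'^\bullet$, compatible with the
augmentations and with the cochains on $\cP$. Hence
$f^*\beta=\epsilon'^{-1}\alpha'$ is an isomorphism, and $f^*$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cm}]
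Set $\cP=\cA_p(\Gamma)$. As $G$ is a $p'$-group, $\cP$ consists of all nonidentity
$p$-subgroups of $\Gamma$, and its maximal chains have length $r-1$. We may assume
that $r\geq2$. We shall construct a map $f$ as in Lemma~\ref{L:nerve} which factors
through an $(r-2)$-connected complex.

\step1 List the elements of $\Gamma-G$ as $g_1,\dots,g_N$. Let $\cJ$ be the
simplicial complex of independent subsets of $\Gamma-G$, and for $E\in\cP$ let
$\cJ_E$ be the subcomplex of independent subsets of $E$. These are the
independence complexes of matroids of rank $r$ and $\rk E$. So they are
$(r-2)$-connected and $(\rk E-2)$-connected, respectively \cite{Bjo92}. A simplex
$E_0<\dots<E_d=E$ of $\cP$ has dimension $d\leq\rk E-1$. Extending over one
simplex at a time, we obtain a continuous map
\[
h\colon|\cP|\to|\cJ|\qquad\text{with}\qquad
h(|\cP_{\leq E}|)\subseteq|\cJ_E|\quad\text{for all }E\in\cP.
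\]

\step2 We construct a family of covers. Let $\PP=\PP^{N-1}$ over $\ZZ_p[\zeta]$,
with coordinates $x_1,\dots,x_N$. Set
\[
t_0=0,\qquad t_j=x_1+\dots+x_j,\qquad g_0=g_{N+1}=1,\qquad
\gamma_j=g_jg_{j+1}^{-1}\quad(0\leq j\leq N).
\]
The total space of the tautological line bundle on $\PP$ consists of pairs $(x,z)$
modulo $(x,z)\sim(cx,c^{-1}z)$. Let $\cU$ be the open subset on which all the
functions $1+\varpi^pt_jz$ are invertible. It is smooth over $\PP$, with
geometrically connected fibres and with the section $z=0$. In characteristic $p$,
each fibre is the affine $z$-line. In characteristic $0$, the substitution
$t=-1/(\varpi^pz)$ turns $1+\varpi^pt_jz$ into $1-t_j/t$. It identifies the fibre
with $\PP^1-\{t_0,\dots,t_N\}$, and the section with $t=\infty$.

By Lemma~\ref{L:as}(a), the equations $\wp(w_j)=t_jz$, $1\leq j\leq N$, define a
$(\ZZ/p)^N$-torsor over $\cU$. Let $\cX\to\cU$ be the $A$-torsor obtained from it
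by sending the $j$-th generator to $\bar\gamma_j$. The solution $w_j=0$ gives a
section $e$ of $\cX$ over $z=0$. On a complex fibre with distinct $t_j$, the
monodromy of $\cX$ around $t_j$ is $\bar\gamma_j$.

Let $P^\circ\subset\PP_\CC$ be the open set where the $t_j$ are distinct. Let
$\Sigma\subset\PP(\CC)$ be the real simplex given by $x_j\geq0$ and $\sum x_j=1$.
Its interior lies in $P^\circ$. At an interior point we have the cover
$Y(\gamma_0,\dots,\gamma_N)$ of Section~\ref{S:covers}, glued by $g_j$ along the
interval $(t_{j-1},t_j)$ and by $1$ along the arc through $\infty$.

Over $P^\circ$, the space $\cU(\CC)$ is a topological fibre bundle with a section,
so its fundamental group is a semidirect product. The stabilizer in
$\pi_1(P^\circ)$ of the monodromy homomorphism of $Y(\gamma_0,\dots,\gamma_N)$ has
finite index. By the Riemann existence theorem, we obtain a connected finite
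\'etale cover $T^\circ\to P^\circ$, a $\Gamma$-torsor $Y$ over $\cU_{T^\circ}$, and
a section $y$ of $Y$ over $z=0$. There is a lift $\iota$ of the interior of
$\Sigma$ to $T^\circ$ along which the fibre of $Y$ is the unramified part of
$Y(\gamma_0,\dots,\gamma_N)$, with $y$ the point above $\infty$ on the
distinguished sheet. The $A$-torsors $Y/G$ and $\cX_{T^\circ}$ are both
trivialized along $z=0$, and they have the same monodromy on a fibre. So they are
isomorphic, with $y$ mapping to $e$.

\step3 We extend the family to characteristic $p$. All these data are defined over
a finite extension of $\QQ_p(\zeta)$, with ring of integers $\cO$ say. Let $\cT$
be the normalization of $\PP_\cO$ in $T^\circ$. It is finite over $\PP_\cO$. Let
$T$ be its generic fibre.

Apply Lemma~\ref{L:extend} to $\cU_T\to T$, with the group $\Gamma$ and the section
$z=0$. It shows that $Y$ extends over $\cU_T$. By normality, the section $y$ and
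the isomorphism $Y/G\cong\cX$ extend as well. Now $Y$ is a $G$-torsor over
$\cX_T$, and it is trivial along the sections $ae$, $a\in A$. These sections meet
every component of every geometric fibre of the smooth morphism $\cX_\cT\to\cT$.
Since $|G|$ is invertible on $\cT$, a second application of Lemma~\ref{L:extend}
extends $Y$ to a $G$-torsor $\cY$ over $\cX_\cT$. By normality again, $\cY$ is a
$\Gamma$-torsor over $\cU_\cT$ with a section $y$ over $z=0$, and
$\cY/G=\cX_\cT$.

\step4 For $m\in\cT$, let $E(m)$ be the stabilizer in $\Gamma$ of the connected
component of the fibre $\cY_m$ which contains $y(m)$. This is the geometric
monodromy group of $\cY_m\to\cU_m$. As $\cY\to\cT$ is smooth, the union $\cY^0$ of
these components is open in $\cY$ \cite[15.6.5]{EGA}. Now $\gamma\in E(m)$ if and
only if $\gamma y(m)\in\cY^0$, so this is an open condition on $m$.

Let $\cV\subseteq\cT$ be the closed set of points at which
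$\{g_j\mid x_j\neq0\}$ is independent. It is the preimage of a union of coordinate
subspaces of $\PP_\cO$, so it is proper over $\cO$. By the last paragraph, the sets
\[
\cV_E=\{m\in\cV\mid E(m)\leq E\},\qquad E\in\cP,
\]
are closed.

We claim that $E(m)\in\cP$ for each geometric point $m$ of the special fibre of
$\cV$. For $\chi\in\Hom(A,\FF_p)$, the corresponding quotient of $\cX_m$ is the
curve $w^p-w=c_\chi z$, where
\[
c_\chi=\sum_{j=0}^N\chi(\bar\gamma_j)\,t_j=\sum_{j=1}^N\chi(\bar g_j)\,x_j.
\]
By Lemma~\ref{L:as}(b), the components of $\cX_m$ are affine lines. An affine line
has no nontrivial connected \'etale Galois cover of degree prime to $p$, by the
Riemann--Hurwitz formula. Hence $\cY_m\to\cX_m$ is split, so $E(m)\cap G=1$ and
$E(m)$ is a $p$-group. Next, some $x_k$ is nonzero at $m$. By independence, there
is $\chi$ with $\chi(\bar g_k)=1$ and with $\chi(\bar g_j)=0$ for all other $j$
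such that $x_j\neq0$. Then $c_\chi=x_k\neq0$, so $\cX_m\to\cU_m$ is not split, and
$E(m)\neq1$. This proves the claim. In particular, $\{E\mid m\in\cV_E\}$ has the
least element $E(m)$.

\step5 The map $T(\CC)\to\PP(\CC)$ is proper with finite fibres, and each point of
$\Sigma$ has arbitrarily small neighborhoods which meet the interior of $\Sigma$ in
a connected set. It follows that $\iota$ extends to a continuous lift
$\iota\colon\Sigma\to T(\CC)$.

Let $x\in\Sigma$. The fundamental group of the fibre of $\cU$ at $x$ is generated
by loops which run from $\infty$ through the upper half plane, cross a nonempty
interval $(t_{j-1},t_j)$, and return through the lower half plane. Such a loop
persists in nearby fibres. Comparison with an interior point of $\Sigma$ shows
that its monodromy at $\iota(x)$ is $g_j$. Thus
\[
E(\iota(x))=\gen{g_j\mid x_j\neq0}.
\]
Regard $|\cJ|$ as a subcomplex of $\Sigma$, with $g_j$ as the $j$-th vertex. Then
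$\iota(|\cJ|)\subseteq\cV(\CC)$, and $\iota(|\cJ_E|)\subseteq\cV_E(\CC)$ for each
$E\in\cP$.

\step6 Lemma~\ref{L:nerve} now applies to $f=\iota\circ h$. It shows that
$h^*\colon H^*(|\cJ|;\FF_\ell)\to H^*(|\cP|;\FF_\ell)$ is surjective for every
prime $\ell$. By Step 1, $\tilde H^i(|\cP|;\FF_\ell)=0$ for $i\leq r-2$. The
universal coefficient theorem then gives $\tilde H_i(|\cP|;\ZZ)=0$ for
$i\leq r-2$, which is the first assertion.

It remains to consider the other open intervals. Those bounded above by a member
of $\cP$ are posets of nonzero proper subspaces of vector spaces, and they have
homology only in the top dimension by the Solomon--Tits theorem. Any $E\in\cP$ is
conjugate into $A$, and for $E\leq A$ we have
\[
\cP_{>E}\cong\cA_p(C_\Gamma(E)/E)=\cA_p(C_G(E)\rtimes(A/E)).
\]
This poset is empty if $E=A$, and otherwise the first assertion applies to it. So
$\cP$ is Cohen--Macaulay over $\ZZ$.
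\end{proof}

\section{Cores and automorphisms of linking systems}\label{S:kappa}

We now return to linking systems. Let $G$ be a finite group with Sylow
$p$-subgroup $S$. The objects of $\cL=\cL_S^c(G)$ are the $p$-centric subgroups of
$S$, and the set of morphisms from $P$ to $Q$ is $N_G(P,Q)/O_{p'}(C_G(P))$. An
automorphism of $G$ which normalizes $S$ acts on $\cL$, and this defines
$\kappa_G$. Each class in $\ker(\kappa_G)$ has a representative which acts as the
identity on $\cL$ \cite[Section~5]{GL21}.

A finite group $M$ is \emph{$p$-constrained} if $O_p(M/O_{p'}(M))$ contains its
centralizer in $M/O_{p'}(M)$. This property passes to normal subgroups, and by
\cite[8.2.12]{KS04} it implies that
\begin{equation}\label{E:constr}
O_{p'}(C_M(P))\leq O_{p'}(M)\qquad\text{for each $p$-subgroup $P$ of $M$.}
\end{equation}
The first half of the next proof is the usual signalizer functor method; compare
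\cite{GW72}.

\begin{proof}[Proof of Theorem~\ref{T:kappa}]
Set $\theta(a)=O_{p'}(C_G(a))$ for each $a\in G$ of order $p$. If $a$ and $b$
commute, then $\theta(a)\cap C_G(b)$ is a normal $p'$-subgroup of
$C_{C_G(b)}(a)$, so it lies in $\theta(b)$ by \eqref{E:constr}. Thus $\theta$
restricts to an $A$-signalizer functor for each vertex $A$ of $\mathfrak G$. By
Theorem~\ref{T:sft}, $W_A=\gen{\theta(a)\mid a\in A^\#}$ is a $p'$-group with
$C_{W_A}(a)=\theta(a)$. By \eqref{E:gen}, $W_A=\gen{\theta(d)\mid d\in D^\#}$ for
each noncyclic $D\leq A$. As $\mathfrak G$ is connected, $W_A$ is independent of
$A$. So it is normal in $G$, and hence trivial. Thus $\theta(a)=1$ whenever $a$
lies in a vertex of $\mathfrak G$.

This applies to an element $z$ of order $p$ in $Z(S)$. Each $p$-centric $P\leq S$
contains $z$, so $O_{p'}(C_G(P))\leq\theta(z)=1$ by \eqref{E:constr}. This proves
the first statement.

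Now let $\alpha$ be an automorphism of $G$ which acts as the identity on $\cL$, and
set $C=C_G(\alpha)$. By the first statement, $C$ contains $N_G(P)$ for each
$p$-centric $P\leq S$. In particular $S\leq C$, and $C$ controls $G$-fusion in $S$
by Alperin's fusion theorem.

We claim that $N_G(D)\leq C$ whenever $1\neq D\leq C$ and $D$ lies in a vertex of
$\mathfrak G$. After conjugating in $C$, we may assume that $D\leq S$ and that
$N_S(D)$ is a Sylow $p$-subgroup of $N=N_G(D)$. For $d\in D^\#$, we have
$O_{p'}(N)=O_{p'}(C_G(D))\leq\theta(d)=1$. So $P=O_p(N)$ satisfies
$D\leq P\leq S$ and $C_G(P)=C_N(P)\leq P$. Thus $P$ is $p$-centric and
$N\leq N_G(P)\leq C$, as claimed.

If a vertex $A$ lies in $C$ and $B$ is adjacent to $A$, then
$B\leq N_G(A\cap B)\leq C$. So every vertex lies in $C$. Fix a vertex $A\leq S$,
and let $g\in G$. Then ${}^gA\leq C$, so ${}^{cg}A\leq S$ for some $c\in C$. By
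control of fusion, $cg\in C\cdot C_G(A)=C$. Hence $C=G$ and $\alpha=1$.
\end{proof}

\end{document}
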